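\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rmG}{\mathrm{G}}
\newcommand{\rmS}{\mathrm{S}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\rmSp}{\mathrm{Sp}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fraksl}{\mathfrak{sl}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakk}{\mathfrak{k}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakz}{\mathfrak{z}}
\newcommand{\osc}{\mathcal{O}}
\newcommand{\scrC}{\mathcal{C}}
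\newcommand{\scrE}{\mathcal{E}}
\newcommand{\scrF}{\mathcal{F}}
\newcommand{\fetth}{\boldsymbol{h}}
\newcommand{\g}[2]{\langle #1,#2\rangle}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Iso}{\mathrm{I}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rmi}{\mathrm{i}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Parallel submanifolds of Riemannian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We determine the submanifolds with parallel second fundamental form of an arbitrary Riemannian symmetric space, in terms of totally geodesic and symmetric submanifolds. Up to covering, a complete parallel submanifold is an extrinsic product inside a totally geodesic submanifold. The factors are a symmetric submanifold, extrinsic circles, and surfaces of two kinds: an orbit of the principal $\SO(3)$ in $\rmG_2/\SO(4)$, and certain flat surfaces in products of complex projective planes. In particular, an irreducible complete parallel submanifold of dimension at least three is always symmetric in a totally geodesic submanifold. We also determine exactly to which ambient spaces Jentsch's theorem on the real 2-Grassmannian extends.
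\end{abstract}

\section{Introduction}
Throughout, $N$ is a Riemannian symmetric space, with no restriction on its rank or type. We study the \emph{parallel} submanifolds of $N$, that is, those whose second fundamental form is covariantly constant. The basic examples are the \emph{symmetric} submanifolds, which are preserved by the reflections in their normal spaces. In Euclidean space there are no other complete examples, by the work of D.~Ferus~\cite{Fe}; see also~\cite{Str}. The symmetric submanifolds of all symmetric spaces have been classified by H.~Naitoh and others, see~\cite{N2,BENT} and~\cite[Ch.~9]{BCO}.

A symmetric submanifold of a totally geodesic submanifold of $N$ is still parallel in $N$. Let us call such a submanifold \emph{essentially symmetric}. If $N$ has rank one, then all complete parallel submanifolds of dimension at least two are essentially symmetric~\cite[Ch.~9]{BCO}. T.~Jentsch~\cite{J} proved the same for the Grassmannian $\Gr_2^+(\R^{n+2})$ of oriented 2-planes and for its non-compact dual, by going through the pairs of curvature invariant subspaces. He asked what happens in the other spaces of rank two. Further results in higher rank concern special classes, such as K\"ahler submanifolds of Hermitian and quaternionic K\"ahler symmetric spaces~\cite{Ts,ADM} and minimal 2-spheres in complex 2-Grassmannians~\cite{JL}, or the weaker property of extrinsic homogeneity~\cite{J2,J3}.

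We solve the problem for all ambient spaces at once. Besides curves, two kinds of surfaces have to be added to the symmetric submanifolds.

\begin{example}[The principal sphere]\label{ex:G2}
Let $e_{\pm1},e_{\pm2}$ be Chevalley generators of the complexified Lie algebra of the compact group $\rmG_2$, such that $\bar e_i=-e_{-i}$ and $e_1$ belongs to the short simple root. The involution $e_{\pm1}\mapsto-e_{\pm1}$, $e_{\pm2}\mapsto e_{\pm2}$ defines the symmetric space $\rmG_2/\SO(4)$, of dimension eight and rank two. The real and imaginary parts of $\sqrt6\,e_1+\sqrt{10}\,e_2$ generate a principal subgroup $\SO(3)\subset\rmG_2$ in the sense of~\cite{Ko}. Its orbit through the base point is a surface. We call the universal covering $\rmS^2\to\rmG_2/\SO(4)$ of this orbit the \emph{principal sphere}.
\end{example}

\begin{example}[Clifford planes]\label{ex:Clifford}
With $\zeta:=\exp(2\pi\rmi/3)$, the map
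\[
\phi:\C\to\CP^2,\qquad z\mapsto\big[\exp(\rmi\re z):\exp(\rmi\re\zeta z):\exp(\rmi\re\zeta^2z)\big]
\]
covers the minimal Clifford torus, a well known symmetric submanifold (cf.~\cite{N1}). Let $u_1,\dots,u_k$ be complex numbers of modulus one whose sixth powers are pairwise distinct. We call
\[
\Phi_u:\C\to(\CP^2)^k,\qquad z\mapsto\big(\phi(u_1z),\dots,\phi(u_kz)\big)
\]
a \emph{Clifford plane}. Each factor may carry its own positive multiple of the Fubini--Study metric, and $\C$ carries the induced flat metric.
\end{example}

An immersion is \emph{full} if no proper totally geodesic submanifold contains its image.

\begin{theorem}[Main Theorem]\label{th:main}
Let $f:M\to N$ be a parallel isometric immersion of a complete, simply connected Riemannian manifold into a Riemannian symmetric space. Then there are a Riemannian splitting $M=M_0\times\dots\times M_r$ with $r\ge0$, simply connected symmetric spaces $N_0,\dots,N_r$, isometric immersions $f_i:M_i\to N_i$, and a totally geodesic isometric immersion $\iota:N_0\times\dots\times N_r\to N$ such that
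\[
f=\iota\circ(f_0\times f_1\times\dots\times f_r).
\]
Here $f_0$ is symmetric ($M_0$ and $N_0$ may be points), and each $f_i$ with $i\ge1$ is, up to homothety, one of the following:
\begin{itemize}
\item[(I)] a full extrinsic circle in a symmetric space of dimension at least three;
\item[(II)] the principal sphere in $\rmG_2/\SO(4)$;
\item[(III)] a Clifford plane in $(\CP^2)^k$ with $k\ge2$.
\end{itemize}
Conversely, every immersion of this form is parallel. It is essentially symmetric if and only if $r=0$.
\end{theorem}

The theorem also gives the local classification, since every parallel submanifold extends to a complete one~\cite[Theorem~7]{JR}. We do not list the totally geodesic submanifolds $\iota$; that is a separate problem. The proof uses no classification of totally geodesic or symmetric submanifolds.

As consequences, we obtain an intrinsic condition on $M$ which forces essential symmetry (Corollary~\ref{co:intrinsic}), the answer to Jentsch's question in every rank (Corollary~\ref{co:ambient}), and an extension of his homogeneity theorem (Corollary~\ref{co:homogeneous}).

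\subsection{Overview}\label{se:overview}
From now on $M$ is complete and simply connected, and $f:M\to N$ is a parallel isometric immersion with second fundamental form $h$. As in~\cite{J}, submanifolds are allowed to be immersed. In particular, a totally geodesic submanifold will be a totally geodesic isometric immersion $\iota:\bar N\to N$ of a simply connected symmetric space.

\begin{definition}
The immersion $f$ is \emph{symmetric} if $M$ is a symmetric space, with geodesic symmetries $\sigma_p^M$, and for each $p\in M$ there is an isometry $\sigma_p^\bot$ of $N$ with $\sigma_p^\bot\circ f=f\circ\sigma^M_p$ whose differential at $f(p)$ is the identity on the normal space. It is \emph{essentially symmetric} if $f=\iota\circ\bar f$ with $\iota$ totally geodesic and $\bar f$ symmetric.
\end{definition}

Fix $p\in M$ and put
\[
\frakp:=T_{f(p)}N,\qquad W:=T_pM\subset\frakp,\qquad U:=\operatorname{span}h(W,W),\qquad V:=W\oplus U.
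\]
Thus $U$ is the first normal space and $V$ is the second osculating space. The pair $(W,h_p)$ is the \emph{2-jet} of $f$. We write $R$ for the curvature tensor of $N$, with the sign convention $R_{u,v}=[\nabla_u,\nabla_v]-\nabla_{[u,v]}$. A subspace $\bar V\subset\frakp$ is \emph{curvature invariant} if $R_{u,v}w\in\bar V$ for all $u,v,w\in\bar V$. We use three standard facts.
\begin{itemize}
\item[(S1)] The curvature invariant subspaces are the tangent spaces of totally geodesic submanifolds. A linear homothety between tangent spaces of simply connected symmetric spaces which preserves the $(1,3)$ curvature tensor is the differential of a homothety (E.~Cartan, see~\cite{He}).
\item[(S2)] Two parallel isometric immersions $M\to N$ coincide if their values, differentials and second fundamental forms agree at one point (W.~Str\"ubing~\cite{Str}).
\item[(S3)] If $V$ lies in a curvature invariant subspace $\bar V$, then $f$ factors through the totally geodesic submanifold tangent to $\bar V$ (P.~Dombrowski~\cite{D}; see also~\cite{J1}). Hence $f$ is full if and only if $\frakp$ is the only curvature invariant subspace containing $V$.
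\end{itemize}

It is known that $f$ is essentially symmetric precisely if $V$ is curvature invariant (Proposition~\ref{p:symmetric}). To decide when this happens, we use the skew-symmetric maps $\fetth_x\in\so(V)$, $x\in W$, given by
\[
\fetth_x(y+\xi):=h(x,y)-S_\xi x\qquad(y\in W,\ \xi\in U),
\]
where $S$ is the shape operator. They act on tensors over $V$ as derivations. A subspace preserved by all of them is called \emph{$\fetth$-invariant}.

\begin{definition}\label{de:indecomposable}
A subspace $V'\subset V$ is \emph{graded} if $V'=(V'\cap W)\oplus(V'\cap U)$. We call $f$ \emph{indecomposable} if $h\neq0$ and the only graded $\fetth$-invariant subspaces of $V$ are $\{0\}$ and $V$. We call $f$ a \emph{surface of complex type} if there are linear isometries $W\cong\C$ and $U\cong\C$ under which $h(z,w)=\kappa zw$ for some $\kappa>0$.
\end{definition}

In Section~\ref{se:general} we split $f$ into indecomposable factors. For such a factor, the component of $R$ normal to $V$ takes its values in the commutant of the maps $\fetth_x$, which has dimension at most four. The first Bianchi identity then forces this component to vanish, except for curves and surfaces of complex type. In Section~\ref{se:surfaces} we attach to a surface of complex type a system of Chevalley generators with Cartan matrix
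$\left(\begin{smallmatrix}2&-m\\-1&2\end{smallmatrix}\right)$, $1\le m\le4$.
The values $m=1,2$ give symmetric surfaces, $m=3$ gives the principal sphere, and the affine case $m=4$ gives the Clifford planes.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{p:splitting}, $f$ is a product of an isometry and of full indecomposable parallel immersions, followed by a totally geodesic immersion. Consider one of the indecomposable factors. If its second osculating space is curvature invariant, then this space is the whole tangent space of the target, and the factor is symmetric by Proposition~\ref{p:symmetric}. Let $f_0$ be the product of these factors and the isometry. By Theorem~\ref{th:reduction}, each remaining factor is a curve or a surface of complex type. Such a curve is of Type~(I), because the non-geodesic parallel curves are the extrinsic circles~\cite{NY}. Such a surface is of Type~(II) or~(III) by Theorem~\ref{th:surfaces}.

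Conversely, the immersions of Types (I)--(III) are parallel and full, see Theorem~\ref{th:surfaces}. Products and compositions with totally geodesic immersions preserve parallelity. If $r=0$, then $f$ is essentially symmetric by definition. If $r\ge1$, then the second osculating space of $f_1$ has dimension less than $\dim N_1$, so by fullness it is not curvature invariant. It is the intersection of $V$ with the tangent space of $N_1$. Hence $V$ is not curvature invariant either, and Proposition~\ref{p:symmetric} applies.
\end{proof}

The domains in (I)--(III) are $\R$, $\rmS^2$ and $\R^2$, and the target in (II) has planes of positive curvature. This gives:

\begin{corollary}\label{co:intrinsic}
If no de~Rham factor of $M$ is Euclidean or a 2-sphere, then $f$ is essentially symmetric. If $N$ has non-positive curvature, it suffices that $M$ has no Euclidean factor. \qed
\end{corollary}

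\begin{corollary}[Ambient spaces without exceptions]\label{co:ambient}
For a symmetric space $N$ the following are equivalent.
\begin{enumerate}
\item Every complete parallel submanifold of dimension at least two is essentially symmetric.
\item No totally geodesic submanifold is homothetic to $\rmG_2/\SO(4)$, and none has the form $\R\times N'$ with $N'$ of non-constant sectional curvature.
\end{enumerate}
An irreducible $N$ has these properties if and only if it has rank one, or has restricted root system $A_2$ or $B_2$, or is of non-compact type with restricted root system $G_2$. They also hold for every product of two factors each of which is a line, a sphere or a real hyperbolic space, of arbitrary curvatures.
\end{corollary}

\begin{proof}
If (a) fails, then some $f$ with $\dim M\ge2$ has a factor $f_1$ of Type (I), (II) or (III). In the last two cases (b) clearly fails. In the first, $N_1$ has a tangent plane which is not curvature invariant, so its curvature is not constant. Some other $N_j$ has positive dimension and contains a geodesic, so (b) fails again.

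Conversely, a totally geodesic $\rmG_2/\SO(4)$ contains the principal sphere. If $N'$ has non-constant curvature, then by Cartan's axiom of planes some tangent plane of $N'$ is not curvature invariant. Let $c$ be an extrinsic circle osculating this plane. By Proposition~\ref{p:symmetric}, the parallel surface $\Id_\R\times c$ in $\R\times N'$ violates (a).

Now let $N$ be irreducible, let $\fraka\subset\frakp$ be maximal Abelian, and let $\frakp_\alpha$ be the root spaces. For $0\ne u\in\fraka$, the vectors which are orthogonal to $u$ and commute with $u$ form the space
\[
(\fraka\cap u^\bot)\oplus\bigoplus_{\alpha>0,\ \alpha(u)=0}\frakp_\alpha .
\]
Together with $u$, it spans the tangent space of a totally geodesic $\R\times N_u$. Every totally geodesic $\R\times N'$ is congruent to one with $N'$ totally geodesic in some $N_u$. If $N$ has rank one, then (b) is clear. If the rank is at least three and a root vanishes on $u$, then $N_u$ is non-flat of rank at least two, so (b) fails.

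If the rank is two, then $N_u$ is a line or a space of rank one, and its curvature is non-constant exactly if two positive roots $\alpha,2\alpha$ vanish on $u$. So the second condition in (b) says that the root system is $A_2$, $B_2$ or $G_2$. A totally geodesic $\rmG_2/\SO(4)$ shares a maximal flat with $N$, and its roots are roots of $N$. It can therefore occur only if $N$ is of compact type with root system $G_2$. Then $N$ is $\rmG_2/\SO(4)$ or the group $\rmG_2$, and it does occur, in the group by the Cartan embedding.

Finally, let $N$ be one of the stated products. If $u=(u_1,u_2)$ and $v=(v_1,v_2)$ are tangent to the two factors of a totally geodesic $\R\times N'$, then $R_{u,v}u=0$, whence $u_1\wedge v_1=0$ and $u_2\wedge v_2=0$. So $N'$ has dimension at most one or lies in a factor of $N$. The Lie triple system of a totally geodesic $\rmG_2/\SO(4)$ is simple, so it would project injectively into one factor. This is impossible because its rank is two.
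\end{proof}

Thus the simply connected irreducible compact spaces of higher rank with property (a) are
\[
\begin{gathered}
\SU(3)/\SO(3),\quad \SU(3),\quad \SU(6)/\rmSp(3),\quad \mathrm{E}_6/\mathrm{F}_4,\\
\Gr_2^+(\R^{n+2})\ (n\ge3),\quad \rmSp(2),\quad \Gr_2(\bbH^4).
\end{gathered}
\]
As $\Gr_2^+(\R^4)=\rmS^2\times\rmS^2$, Corollary~\ref{co:ambient} contains the main theorem of~\cite{J}. Property (a) fails for $\Gr_2(\C^n)$ and $\Gr_2(\bbH^n)$ with $n\ge5$.

The next statement was proved in~\cite{J2,J3} for $N$ of compact or non-compact type, under the assumption that all de~Rham factors of $M$ have dimension at least three.

\begin{corollary}[Homogeneity]\label{co:homogeneous}
Suppose that $M$ has no Euclidean factor and that $f$ maps none of the de~Rham factors through $p$ into a flat of $N$. Then $f(M)$ is an orbit of a subgroup of the isometry group $\Iso(N)$.
\end{corollary}

\begin{proof}
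Decompose $f$ as in Proposition~\ref{p:splitting}. By the proof of Theorem~\ref{th:main}, each indecomposable factor $f_i:M_i\to N_i$ is the principal sphere, or is symmetric with second osculating bundle $f_i^*TN_i$. In the latter case, the Euclidean factor of $N_i$ defines a parallel subbundle of $f_i^*TN_i$. It is invariant under the extrinsic symmetries, hence graded. Splitting the derivatives of its tangent and normal sections into components shows that it is $\fetth$-invariant. It is not the whole bundle, by hypothesis, so it is zero.

Thus $\bar N:=\prod N_i$ has no Euclidean factor. Every $g$ in the identity component $\Iso^0(\bar N)$ is then a product of geodesic symmetries, so $\iota\circ g=g'\circ\iota$ for some $g'\in\Iso(N)$. It remains to note that each $f_i(M_i)$ is an orbit of a subgroup of $\Iso^0(N_i)$. For a symmetric factor, take the group generated by the products $\sigma^\bot_q\circ\sigma^\bot_{q'}$.
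\end{proof}

\section{Second osculating spaces of parallel submanifolds}\label{se:general}
Sections~\ref{se:curvature} and~\ref{se:symmetric} collect facts which, apart from Proposition~\ref{p:Sigma}~(d), can be found in~\cite{J1} and~\cite[Sections~2.1, 2.2]{J}. According to these papers, some of them were also obtained by E.~Heintze. We include short proofs. Then we prove the splitting into indecomposable factors and the reduction to curves and surfaces.

Let $\frakk\subset\so(\frakp)$ be the span of the maps $R_{u,v}$ with $u,v\in\frakp$. Since $R$ is parallel,
\begin{equation}\label{eq:derivation}
[A,R_{u,v}]=R_{Au,v}+R_{u,Av}\qquad(A\in\frakk,\ u,v\in\frakp).
\end{equation}
In particular, the kernel of each $A\in\frakk$ is curvature invariant.

\subsection{The curvature tensor along a parallel submanifold}\label{se:curvature}
An endomorphism of $V$ is \emph{even} if it preserves $W$ and $U$, and \emph{odd} if it maps each of them into the other. We identify $\Lambda^2V$ with $\so(V)$, so that the even elements form $\Lambda^2W\oplus\Lambda^2U$ and $\fetth_x$ acts by the commutator. We also write $R(u\wedge v)=R_{u,v}$.

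Because $h$ is parallel, the second osculating spaces form a subbundle $\osc\subset f^*TN$ which is parallel both for $\nabla^N$ and for $\nabla:=\nabla^M\oplus\nabla^\bot$. On $\osc$ we have $\nabla^N_x=\nabla_x+\fetth_x$ and $\nabla\fetth=0$. Let $D$ be the curvature tensor of $\nabla$ on $\osc$. It is even and restricts to $R^M$ on $W$. For $x,y,z,w\in W$ we obtain
\begin{align}
R_{x,y}|_V&=D_{x,y}+[\fetth_x,\fetth_y],\label{eq:Gauss}\\
D_{x,y}\,h(z,w)&=h(D_{x,y}z,w)+h(z,D_{x,y}w).\label{eq:semiparallel}
\end{align}
In particular, $R_{x,y}$ preserves $W$ and $U$.

\begin{lemma}\label{le:transport}
Let $\scrE\subset\scrF$ be subbundles of a direct sum of tensor bundles of $\osc$. If $\scrE$ is $\nabla$-parallel and $\scrF$ is $\nabla^N$-parallel, then $\scrF_p$ contains the $\fetth$-invariant subspace generated by $\scrE_p$.
\end{lemma}

\begin{proof}
For a section $s$ of $\scrE$, the vector $\fetth_x\cdot s=\nabla_x^Ns-\nabla_xs$ lies in $\scrF$. So $\scrE+\fetth(TM)\cdot\scrE$ is contained in $\scrF$. It is the image of a $\nabla$-parallel homomorphism, hence again a $\nabla$-parallel subbundle. Now iterate.
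\end{proof}

\begin{proposition}\label{p:Sigma}
Let $\Sigma\subset\Lambda^2V$ be the $\fetth$-invariant subspace generated by $\Lambda^2W$.
\begin{enumerate}
\item $M$ is a symmetric space.
\item For $\omega\in\Sigma$ and $x\in W$ we have $R(\omega)V\subset V$ and
\begin{equation}\label{eq:equivariance}
R(\fetth_x\cdot\omega)|_V=[\fetth_x,R(\omega)|_V].
\end{equation}
\item We have $\Lambda^2U\subset\Sigma$, and $R(\omega)|_V$ is even for all $\omega\in\Lambda^2W\oplus\Lambda^2U$.
\item Each element of the orthogonal complement $\Sigma^\bot\subset\so(V)$ is odd and commutes with all $\fetth_x$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), differentiate $\g{R_{x,y}z}{w}$ for four $\nabla$-parallel tangent fields along a curve. Each resulting term has three tangent entries and one normal entry, so it vanishes. Thus the restriction of $R$ to $TM$ is $\nabla$-parallel, and so is $R^M$ by~\eqref{eq:Gauss}.

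For (b), it follows from (a) and~\eqref{eq:semiparallel} that $D$ is $\nabla$-parallel. By~\eqref{eq:Gauss}, so is the map $\Lambda^2TM\to\so(\osc)$, $\omega\mapsto R(\omega)|_\osc$. Let $\scrE$ be its graph, and let
\[
\scrF:=\{(\omega,A)\in\Lambda^2\osc\oplus\so(\osc)\mid R(\omega)v=Av\text{ for all }v\in\osc\}.
\]
This is the kernel of a $\nabla^N$-parallel homomorphism. By Lemma~\ref{le:transport}, $\scrF_p$ contains an $\fetth$-invariant subspace whose first projection is $\Sigma$. This proves (b).

For (c), we have
\[
\fetth_x\cdot\fetth_y\cdot(x\wedge y)=h(x,x)\wedge h(y,y)+\fetth_x\fetth_yx\wedge y+x\wedge\fetth_x\fetth_yy .
\]
The last two terms lie in $\Lambda^2W$, and the vectors $h(x,x)$ span $U$. So $\Lambda^2U\subset\Sigma$, and the statement on parity follows from~\eqref{eq:equivariance}.

For (d), $\Sigma$ contains all even elements by (c), so the elements of $\Sigma^\bot$ are odd. Also, $\Sigma^\bot$ is $\fetth$-invariant. For $A\in\Sigma^\bot$, the commutator $[\fetth_x,A]$ is therefore both even and odd.
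\end{proof}

By (a), \eqref{eq:Gauss} and (S1), the 2-jet determines the Riemannian manifold $M$. By (S2), it then determines $f$ up to an isometry of the domain.

\subsection{Essentially symmetric submanifolds}\label{se:symmetric}
Put $\ker h:=\{x\in W\mid h(x,\cdot)=0\}$.

\begin{proposition}[cf.~\cite{J1}]\label{p:symmetric}
The immersion $f$ is essentially symmetric if and only if $V$ is curvature invariant. If $N$ is simply connected and $V=\frakp$, then $f$ is symmetric.
\end{proposition}

\begin{proof}
Let $V$ be curvature invariant. By (S3) we may assume that $N$ is simply connected and $\osc=f^*TN$. By Proposition~\ref{p:Sigma}~(c), the reflection in the normal space at any $q\in M$ preserves $R$. So it is the differential of an isometry $\sigma_q^\bot$, and (S2) gives $\sigma_q^\bot\circ f=f\circ\sigma_q^M$.

Conversely, let $f$ be essentially symmetric. The extrinsic symmetries show that $R_{x,\xi}\eta\in W$ for $x\in W$ and $\xi,\eta\in U$. With Proposition~\ref{p:Sigma}~(c), we get $R(\Lambda^2V)U\subset V$ at every point. Apply Lemma~\ref{le:transport} to the bundle $\scrE$ with fibres $\Lambda^2V\otimes U$ and to the preimage $\scrF$ of $\osc$ under $R:\Lambda^2\osc\otimes\osc\to f^*TN$. This gives $R(\Lambda^2V)\,\fetth_x\xi\subset V$ for all $x\in W$ and $\xi\in U$. The vectors $\fetth_x\xi$ span the orthogonal complement of $\ker h$ in $W$.

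Finally, for $z\in\ker h$ we have $z\wedge h(x,y)=\fetth_x\cdot(z\wedge y)$, so $z\wedge V\subset\Sigma$. The first Bianchi identity and Proposition~\ref{p:Sigma}~(b) yield $R(\Lambda^2V)z\subset V$.
\end{proof}

\subsection{Splitting into indecomposable factors}\label{se:splitting}
In~\cite[Section~2.5]{J}, curved flats of maximal dimension with parallel second fundamental form are split into products of curves. We now split an arbitrary parallel immersion. The following lemma is a variant of one used there.

\begin{lemma}\label{le:commuting}
Let $V_0,\dots,V_s\subset\frakp$ be subspaces with $V_i\perp V_j$ and $R(V_i\wedge V_j)=0$ for $i\ne j$. Then the smallest curvature invariant subspaces $\bar V_i\supset V_i$ have the same two properties. Moreover, $R(\Lambda^2\bar V_i)\bar V_j=0$ for $i\neq j$, and $\bigoplus\bar V_i$ is curvature invariant.
\end{lemma}

\begin{proof}
For $u\in\frakp$ let $\frakz(u):=\{v\in\frakp\mid v\perp u,\ R_{u,v}=0\}$. If $v,v',v''\in\frakz(u)$, then $A:=R_{v,v'}$ annihilates $u$ by the Bianchi identity. Hence $Av''\perp u$, and $R_{u,Av''}=0$ by~\eqref{eq:derivation}. So $\frakz(u)$ is curvature invariant.

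For $i\neq j$ it follows that $\bar V_j\subset\frakz(u)$ for all $u\in V_i$, and then that $\bar V_i\subset\frakz(v)$ for all $v\in\bar V_j$. The remaining statements follow from the Bianchi identity.
\end{proof}

\begin{proposition}\label{p:splitting}
There are a Riemannian splitting $M=M_0\times\dots\times M_s$ and a totally geodesic submanifold $\iota:N_0\times\dots\times N_s\to N$ such that $f=\iota\circ(f_0\times\dots\times f_s)$, where $f_0:M_0\to N_0$ is an isometry and $f_i:M_i\to N_i$ is a full indecomposable parallel immersion for $i\ge1$.
\end{proposition}

\begin{proof}
By (S3) we may assume that $N$ is simply connected and $f$ is full. The orthogonal complement of a graded $\fetth$-invariant subspace is again graded and $\fetth$-invariant. So there is an orthogonal decomposition
\[
V=V_0\oplus\dots\oplus V_s,\qquad V_i=W_i\oplus U_i,
\]
where $V_0=W_0=\ker h$ and $V_1,\dots,V_s$ are minimal non-zero graded $\fetth$-invariant subspaces. For $x\in W_i$ and $y\in W_j$ with $i\ne j$, the vector $h(x,y)=\fetth_xy=\fetth_yx$ lies in $V_i\cap V_j=\{0\}$. Hence $h(W_i,W_i)$ spans $U_i$, and $\fetth_x$ vanishes on $V_j$ for $x\in W_i$, $i\neq j$.

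First, we show that each $B:=D_{x,y}$ preserves all $W_i$. Let $z\in W_i$ and $w\in W_j$ with $i\ne j$ and $j\ge1$. Equation~\eqref{eq:semiparallel} gives $h(Bz,w)+h(z,Bw)=0$. The two terms lie in $U_j$ and $U_i$, so both vanish. The $W_j$-component of $Bz$ thus lies in $\ker h$, so it is zero. In particular $BW_0\subset W_0$, and skew-symmetry takes care of $j=0$.

The holonomy algebra of the symmetric space $M$ is spanned by the maps $R^M_{x,y}$. So the spaces $W_i$ define a Riemannian splitting $M=M_0\times\dots\times M_s$.

Second, we split $N$. For $x\in W_i$ and $y\in W_j$ with $i\neq j$ we have $R^M_{x,y}=0$, hence $D_{x,y}=0$ by~\eqref{eq:semiparallel}. Also $[\fetth_x,\fetth_y]=0$, so $R_{x,y}|_V=0$. By~\eqref{eq:equivariance}, the space $\{\omega\in\Sigma\mid R(\omega)|_V=0\}$ is $\fetth$-invariant. Applying $\fetth(W_i)$ and $\fetth(W_j)$ to $W_i\wedge W_j$, we see that it contains $V_i\wedge V_j$. Since the kernel of $R(\omega)$ is curvature invariant and $f$ is full, $R(V_i\wedge V_j)=0$.

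Lemma~\ref{le:commuting} and fullness now give an orthogonal decomposition $\frakp=\bigoplus\bar V_i$ into $\frakk$-invariant subspaces. Let $N=N_0\times\dots\times N_s$ be the corresponding splitting. Note that $\bar V_0=V_0$ by~\eqref{eq:Gauss}.

Third, we split $f$. Regard $M_i$ as the slice through $p$. The second fundamental form of $f|_{M_i}$ is the restriction of $h$. If $y,z$ are parallel tangent fields of $M_i$ along a curve with velocity $x$, then $\nabla^N_x\big(h(y,z)\big)=\fetth_xh(y,z)$. This is tangent to $M_i$, since the relation $\fetth_xh(W_i,W_i)\subset W_i$ is preserved by $\nabla$-parallel transport. Hence $f|_{M_i}$ is parallel, with second osculating space $V_i$.

By (S3) we obtain full parallel immersions $f_i:M_i\to N_i$. For $i\ge1$ they are indecomposable by the choice of $V_i$. The map $f_0$ is a local isometry between complete simply connected spaces, hence an isometry. Finally, $f=f_0\times\dots\times f_s$ by (S2).
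\end{proof}

\subsection{Indecomposable parallel submanifolds}\label{se:indecomposable}

\begin{theorem}\label{th:reduction}
Let $f$ be indecomposable. If $V$ is not curvature invariant, then $f$ is a curve or a surface of complex type.
\end{theorem}

\begin{proof}
Let $\scrC$ be the algebra of endomorphisms of $V$ which commute with all $\fetth_x$. As the $\fetth_x$ are skew-symmetric and odd, $\scrC$ is closed under adjoints and is the sum of its even and odd parts $\scrC_+$ and $\scrC_-$. The kernel of an element of $\scrC_\pm$ is graded and $\fetth$-invariant. So every non-zero element of $\scrC_+$ or $\scrC_-$ is invertible. In particular,
\begin{equation}\label{eq:dimC}
\dim\scrC\le2\dim\scrC_+ .
\end{equation}
For $B\in\scrC_+$, the symmetry of $h$ gives
\begin{equation}\label{eq:bilinear}
B\,h(x,y)=h(x,By)=h(Bx,y).
\end{equation}
Hence $BB'h(x,y)=h(Bx,B'y)=B'Bh(x,y)$ for $B,B'\in\scrC_+$. Thus $[B,B']$ vanishes on $U\ne\{0\}$, and so it is zero. Therefore $\scrC_+$ is a field, isomorphic to $\R$ or $\C$.

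Given $\nu\in\frakp$ orthogonal to $V$, define $A_w\in\so(V)$ for $w\in V$ by
\[
\g{A_wu}{v}:=\g{R_{u,v}w}{\nu}\qquad(u,v\in V).
\]
By Proposition~\ref{p:Sigma}~(b) and (d), we have $A_w\in\Sigma^\bot\subset\scrC_-$. The first Bianchi identity reads
\begin{equation}\label{eq:Bianchi}
\g{A_wu}{v}=\g{A_uw}{v}-\g{A_vw}{u}.
\end{equation}
Since $V$ is not curvature invariant, we can choose $\nu$ and $w$ with $A_w\ne0$. Then $A_w$ is invertible. Let $u\in V$ be orthogonal to $\scrC w$. Then so is $v:=A_wu$, because $\scrC$ is closed under adjoints. The right hand side of~\eqref{eq:Bianchi} vanishes, so $A_wu=0$ and $u=0$. We conclude that $V=\scrC w$.

Both $W$ and $U$ are non-zero vector spaces over $\scrC_+$. By~\eqref{eq:dimC}, each has dimension one over $\scrC_+$. If $\scrC_+=\R$, then $f$ is a curve. Otherwise choose $I\in\scrC_+$ with $I^2=-\Id$. Its adjoint is also a square root of $-\Id$ in $\scrC_+$, and $I$ cannot be self-adjoint. So $I$ is an orthogonal complex structure on $W$ and on $U$. By~\eqref{eq:bilinear}, $h$ is complex bilinear, and $f$ is a surface of complex type.
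\end{proof}

\section{Parallel surfaces of complex type}\label{se:surfaces}
This section proves the last ingredient of the Main Theorem.

\begin{theorem}\label{th:surfaces}
Let $N$ be simply connected and let $f$ be a full parallel surface of complex type. Then either $V=\frakp$, or $f$ is, up to homothety, the principal sphere or a Clifford plane with $k\ge2$. Conversely, the principal sphere and the Clifford planes are parallel and full.
\end{theorem}

We extend all tensors, including the metric, complex multilinearly. A bar denotes conjugation and a subscript $\C$ denotes complexification.

\subsection{The examples}\label{se:examples}

\paragraph{The principal sphere.}
In the notation of Example~\ref{ex:G2}, let $\alpha_1,\alpha_2$ be the simple roots and $t_i:=[e_i,e_{-i}]$. Then $[t_1,e_2]=-3e_2$ and $[t_2,e_1]=-e_1$. For $e:=\sqrt6\,e_1+\sqrt{10}\,e_2$ we find $-[e,\bar e]=6t_1+10t_2$ and $[6t_1+10t_2,e]=2e$. So $e$ does define a three-dimensional subgroup.

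Let $\frakk\oplus\frakp$ be the Cartan decomposition. Let $W$ and $U$ be the real planes in $\frakp$ whose complexifications are the sums of the root spaces of $\pm\alpha_1$ and of $\pm(\alpha_1+\alpha_2)$, respectively. They are orthogonal, and $W$ is the tangent space of the orbit. For $x=ze_1+\bar z\bar e_1\in W$ put
\[
A_x:=\sqrt{5/3}\,(ze_2+\bar z\bar e_2)\in\frakk .
\]
The isometries $g_t:=\exp\big(t(x+A_x)\big)$ preserve the orbit and move the base point with initial velocity $x$. For $v\in\frakp$, the vector field $dg_t(v)$ along this curve has covariant derivative $dg_t[A_x,v]$.

Since $\alpha_1-\alpha_2$ and $\alpha_1+2\alpha_2$ are not roots, $[A_x,W]\subset U$ and $[A_x,U]\subset W$. Hence $h(x,y)=[A_x,y]$, and $dg_t(v)$ is $\nabla$-parallel for $v\in W\oplus U$. As $g_t$ preserves $h$, the orbit is parallel. Its 2-jet is given by
\begin{equation}\label{eq:jetG2}
W_\C=\C e_1\oplus\C\bar e_1,\qquad h(e_1,e_1)=\sqrt{5/3}\,[e_2,e_1],\qquad h(e_1,\bar e_1)=0 .
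\end{equation}

If $\bar V\supset W\oplus U$ is curvature invariant, then $[\bar V,\bar V]\oplus\bar V$ is a subalgebra. Its complexification contains $e_1$, $[e_{-1},[e_1,e_2]]=3e_2$ and their conjugates. So $\bar V=\frakp$, and the principal sphere is full.

\paragraph{The Clifford planes.}
Put $\ell_j(z):=\re(\zeta^jz)$ and $\hat\phi:=3^{-1/2}\big(\exp(\rmi\ell_j)\big)_{j=0,1,2}$. Since $\ell_0+\ell_1+\ell_2=0$, this is a horizontal lift of $\phi$ to $\rmS^5$. We have
\[
\ell_j(v)\ell_j(w)=\tfrac12\re(v\bar w)+\tfrac12\ell_j(\overline{vw}).
\]
Therefore the Hermitian product of $\partial_v\hat\phi$ and $\partial_w\hat\phi$ is $\frac12\re(v\bar w)$, so $\phi$ is flat and Lagrangian. The same identity gives
$\partial_v\partial_w\hat\phi=-\frac12\re(v\bar w)\,\hat\phi+\frac{\rmi}2\,\partial_{\overline{vw}}\,\hat\phi$.
For constant vector fields $v,w$ on $\C$ this means that $\nabla^N_v\,d\phi(w)=\frac12J\,d\phi(\overline{vw})$, where $J$ is the complex structure of $\CP^2$.

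Along $\Phi_u$ consider the normal fields $\nu(w):=\big(J\,d\phi(\bar u_j^2\bar w)\big)_{j=1,\dots,k}$. Computing in each factor, we find
\[
\nabla^N_v\,d\Phi_u(w)=\tfrac12\,\nu(vw),\qquad \nabla^N_v\,\nu(w)=-\tfrac12\,d\Phi_u(\bar vw).
\]
So $\Phi_u$ is a flat parallel surface of complex type. Its second fundamental form is
\begin{equation}\label{eq:jetClifford}
h^{\Phi_u}(v,w)=\big(h^\phi(u_jv,u_jw)\big)_{j=1,\dots,k}.
\end{equation}
Fullness is proved at the end of Section~\ref{se:cases}.

\subsection{Chevalley generators}\label{se:Chevalley}
Let $f$ satisfy the hypotheses of Theorem~\ref{th:surfaces}. Consider the Lie algebra $\frakg:=\frakk\oplus\frakp$, with $[u,v]=-R_{u,v}$ and $[A,u]=Au$ for $u,v\in\frakp$ and $A\in\frakk$. Fullness has two consequences, which we use repeatedly: $V$ generates $\frakg$, and an element of $\frakk_\C$ is determined by its restriction to $V$.

After rescaling the metric of $N$, there are isotropic vectors $E\in W_\C$ and $F\in U_\C$ with
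\[
\g{E}{\bar E}=\g{F}{\bar F}=1,\qquad h(E,E)=F,\qquad h(E,\bar E)=0 .
\]
Any isotropic vector of $W_\C$ with $\g{E}{\bar E}=1$ can serve as $E$. By skew-symmetry,
\begin{equation}\label{eq:hE}
\begin{aligned}
\fetth_E&:\quad E\mapsto F,\quad \bar F\mapsto-\bar E,\quad F,\bar E\mapsto0,\\
\fetth_{\bar E}&:\quad \bar E\mapsto\bar F,\quad F\mapsto-E,\quad \bar F,E\mapsto0 .
\end{aligned}
\end{equation}
So $[\fetth_E,\fetth_{\bar E}]$ has the eigenvalue $1$ on $E$ and $-1$ on $F$.

Put $H:=R_{E,\bar E}=[\bar E,E]$. Then $\rmi H$ belongs to $\frakk$ and preserves $W$ and $U$. Hence there are $a,b\in\R$ with
\[
HE=aE,\qquad HF=bF,\qquad H\bar E=-a\bar E,\qquad H\bar F=-b\bar F .
\]
By~\eqref{eq:Gauss}, $D_{E,\bar E}$ has the eigenvalues $a-1$ on $E$ and $b+1$ on $F$. In particular, $M$ is flat exactly if $a=1$. Equation~\eqref{eq:semiparallel} gives $b+1=2(a-1)$, that is,
\begin{equation}\label{eq:ab}
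b=2a-3 .
\end{equation}
Further, \eqref{eq:equivariance} with $\omega=E\wedge\bar E$ gives
\begin{equation}\label{eq:FE}
R_{F,\bar E}|_V=[\fetth_E,H|_V]=(a-b)\,\fetth_E .
\end{equation}

\begin{lemma}\label{le:m}
We have $a=6/(m+2)$ for some $m\in\{1,2,3,4\}$, and $\fetth_E$ extends to an element $X\in\frakk_\C$. The elements
\[
e_1:=\sqrt{2/a}\,E,\qquad e_2:=X,\qquad e_{-i}:=-\bar e_i,\qquad t_i:=[e_i,e_{-i}]
\]
generate $\frakg_\C$ and satisfy the Chevalley--Serre relations for the matrix
$(c_{ij})=\left(\begin{smallmatrix}2&-m\\-1&2\end{smallmatrix}\right)$:
\[
\begin{gathered}
{}[t_1,t_2]=0,\qquad [t_i,e_{\pm j}]=\pm c_{ij}e_{\pm j},\\
[e_i,e_{-j}]=0\quad\text{and}\quad(\ad e_{\pm i})^{1-c_{ij}}e_{\pm j}=0\quad\text{for }i\ne j .
\end{gathered}
\]
\end{lemma}

\begin{proof}
The map $\ad H$ is diagonalizable with real eigenvalues, and it is non-zero by~\eqref{eq:ab}. So the Killing form $\beta$ satisfies
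\[
0<\beta(H,H)=\beta([H,\bar E],E)=-a\,\beta(\bar E,E).
\]
Hence $a\ne0$, and $(E,\,2H/a,\,-2\bar E/a)$ is an $\fraksl_2$-triple. Recall that the weight of a lowest weight vector in a finite-dimensional $\fraksl_2$-module is a non-positive integer.

If $a=b$, then $[\bar E,F]=R_{F,\bar E}=0$ by~\eqref{eq:FE}, and $F$ would be a lowest weight vector of weight $2$. So $a\ne b$, and
\[
X:=(a-b)^{-1}R_{F,\bar E}
\]
extends $\fetth_E$. We have $[\bar E,X]=0$ and $[H,X]=(b-a)X$. Hence $m:=2(a-b)/a$ is a positive integer, and~\eqref{eq:ab} gives $a=6/(m+2)$.

Now $t_1=2H/a$ and $t_2=-[X,\bar X]$, so $t_2E=-E$ and $t_2F=F$. Restricting to $V$, we find $[t_1,t_2]=0$ and $[t_2,X]=2X$. Together with the identities above and their conjugates, this gives all relations but the last. For $i\ne j$, the vector $e_j$ is a lowest weight vector of weight $c_{ij}$ for the triple $(e_i,t_i,e_{-i})$. So the last relation follows from $\dim\frakg<\infty$. The $e_{\pm i}$ generate $\frakg_\C$ because $F=[X,E]$.

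It remains to exclude $m\ge5$, that is, $a<1$. The element $Z:=\frac a2t_1+t_2$ satisfies
\[
[Z,e_1]=(a-1)e_1,\qquad [Z,e_2]=(b-a+2)e_2=(a-1)e_2 .
\]
Suppose that $a<1$. Then the least eigenvalue $\mu$ of $\ad Z$ is negative. Choose a common eigenvector $v$ of $\ad t_1$ and $\ad t_2$ in its eigenspace. Since $\ad e_1$ and $\ad e_2$ lower the eigenvalues of $\ad Z$, they annihilate $v$. So $v$ is a highest weight vector for both triples, and its two weights are non-negative. This gives $\mu\ge0$, a contradiction.
\end{proof}

\subsection{The four Cartan matrices}\label{se:cases}
We finish the proof of Theorem~\ref{th:surfaces} by considering the values of $m$ in turn.

\paragraph{Cases $\boldsymbol{m=1,2,3}$.}
By Serre's theorem~\cite[Section~18.3]{Hu}, the relations in Lemma~\ref{le:m} present the simple complex Lie algebra of type $A_2$, $B_2$ or $G_2$, respectively. So $\frakg_\C$ is this algebra. Since $\bar e_i=-e_{-i}$, the real form $\frakg$ is the compact one. As $e_{\pm1}\in\frakp_\C$ and $e_{\pm2}\in\frakk_\C$, the space $\frakp_\C$ is the sum of the root spaces whose root has an odd coefficient at $\alpha_1$.

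For $m=1,2$ these roots are $\pm\alpha_1$ and $\pm(\alpha_1+\alpha_2)$, so $V=\frakp$. (The surfaces are the conic in $\CP^2$ and the Veronese surface in $\rmS^4$.)

For $m=3$ we obtain the symmetric pair of Example~\ref{ex:G2}. It is irreducible, so $N$ is homothetic to $\rmG_2/\SO(4)$. Moreover $a=6/5$, whence $h(e_1,e_1)=\sqrt{2/a}\,Xe_1=\sqrt{5/3}\,[e_2,e_1]$. Thus the 2-jet of $f$ is~\eqref{eq:jetG2}, and $f$ is the principal sphere.

\paragraph{Case $\boldsymbol{m=4}$.}
Here $a=1$, $b=-1$ and $D=0$, so $H=[X,\bar X]$ by~\eqref{eq:Gauss}. We will split $N$ by means of the eigenspaces of
\[
Q:=\tfrac13R_{E,F}.
\]
Its Hermitian adjoint on $\frakp_\C$ is $Q^*=-\bar Q$.

\emph{Step 1: $Q$ is normal.}
We have $R_{F,\bar E}=2X$. Applying $\ad\bar X$ and using~\eqref{eq:derivation} and~\eqref{eq:hE}, we get $-H+R_{F,\bar F}=-2H$. So $R$ is given on $\Lambda^2V_\C$ by
\begin{equation}\label{eq:table}
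\begin{aligned}
R_{E,\bar E}&=H,&\qquad R_{F,\bar E}&=2X,&\qquad R_{E,F}&=3Q,\\
R_{F,\bar F}&=-H,& R_{\bar F,E}&=2\bar X,& R_{\bar E,\bar F}&=-3Q^* .
\end{aligned}
\end{equation}
Both $X$ and $\bar X$ annihilate $E\wedge F$, so $Q$ commutes with $X$, $\bar X$ and $H$. The Bianchi identity gives $3Q\bar E=-2XE+HF=-3F$. Applying $\bar X$ and conjugating, we obtain
\begin{equation}\label{eq:Q}
Q\bar E=-F,\qquad Q\bar F=E,\qquad Q^*E=\bar F,\qquad Q^*F=-\bar E .
\end{equation}
Therefore $3[Q^*,Q]=R_{\bar F,F}-R_{E,\bar E}=0$.

\emph{Step 2: the spectral components of $V$.}
Write $E=\sum_{\lambda\in\Delta}E_\lambda$ with $E_\lambda\ne0$ and $QE_\lambda=\lambda E_\lambda$. As $QQ^*E=E$, every $\lambda\in\Delta$ has modulus one. The components of $F$ are $F_\lambda:=XE_\lambda$. Comparing components in~\eqref{eq:hE}, we find $XF_\lambda=\bar XE_\lambda=0$ and $\bar XF_\lambda=-E_\lambda$. So $E_\lambda$ and $F_\lambda$ span a two-dimensional space $L_\lambda$, which is invariant under all operators in~\eqref{eq:table}. By~\eqref{eq:Q},
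\[
\bar F=\sum_{\lambda\in\Delta}\bar\lambda E_\lambda,\qquad \bar E=-\sum_{\lambda\in\Delta}\bar\lambda F_\lambda .
\]
Thus the $L_\lambda$ are exactly the non-zero projections of $V_\C$ to the eigenspaces of $Q$. Conjugation exchanges the eigenspaces for $\lambda$ and $-\lambda$, because $\bar Q=-Q^*$. Hence $\Delta=\{\pm\lambda_1,\dots,\pm\lambda_k\}$ with distinct squares $\lambda_j^2$, and $L_{\lambda_j}\oplus L_{-\lambda_j}$ is the complexification of a four-dimensional subspace $P_j\subset\frakp$. The $P_j$ are pairwise orthogonal, and their sum contains $V$.

\emph{Step 3: $R(L_\lambda\wedge L_\mu)=0$ whenever $\lambda+\mu\ne0$.}
By~\eqref{eq:derivation}, $R(L_\lambda\wedge L_\mu)$ lies in the eigenspace of $\ad Q$ for $\lambda+\mu$. Both
\[
2\bar X=\sum_{\lambda,\mu}\bar\lambda\,R_{E_\lambda,E_\mu}\qquad\text{and}\qquad -H=\sum_{\lambda,\mu}\bar\mu\,R_{E_\lambda,F_\mu}
\]
commute with $Q$. Up to order, a non-zero complex number is a sum of two numbers of modulus one in at most one way. So for $\lambda+\mu\ne0$ we obtain
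\[
(\bar\lambda-\bar\mu)\,R_{E_\lambda,E_\mu}=0,\qquad \bar\mu\,R_{E_\lambda,F_\mu}+\bar\lambda\,R_{E_\mu,F_\lambda}=0 .
\]
The first equation gives $R_{E_\lambda,E_\mu}=0$, which is trivially true also for $\lambda=\mu$. Applying $\ad X$ once and twice, we get $R_{E_\lambda,F_\mu}=R_{E_\mu,F_\lambda}$ and $R_{F_\lambda,F_\mu}=0$. The second equation now gives $R_{E_\lambda,F_\mu}=0$.

\emph{Step 4: the factors of $N$.}
Let $\pi_j$ be the orthogonal projection onto $P_j$. It commutes with the operators in~\eqref{eq:table}. The real skew-symmetric maps $X+\bar X$ and $\rmi(X-\bar X)$ restrict to anticommuting complex structures on $V\cong\R^4$, so they act irreducibly there. As $\pi_jE\ne0$, Schur's Lemma shows that $\pi_j|_V$ is a homothety onto $P_j$.

By Step~3, $R(P_i\wedge P_j)=0$ for $i\ne j$, and then $R(\Lambda^2P_i)P_j=0$ by the Bianchi identity. Consequently
\begin{equation}\label{eq:projection}
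R_{\pi_ju,\pi_jv}|_{P_j}=R_{u,v}|_{P_j}\qquad(u,v\in V).
\end{equation}
By~\eqref{eq:table}, each $P_j$ is curvature invariant, and hence so is their sum. Fullness gives $\frakp=P_1\oplus\dots\oplus P_k$, and accordingly $N=N_1\times\dots\times N_k$.

Put $E^j:=\pi_jE$ and $F^j:=\pi_jF$. Relations~\eqref{eq:hE} and~\eqref{eq:Q} hold for the basis $E^j,F^j,\bar E^j,\bar F^j$ of $(P_j)_\C$, with $X,\bar X$ in place of $\fetth_E,\fetth_{\bar E}$. On this space we also have $Q^2=\lambda_j^2\,\Id$ and $Q^*=Q^{-1}$. This determines the matrices of all operators in~\eqref{eq:table}. By~\eqref{eq:projection}, \emph{the components of the $(1,3)$ curvature tensor of $N_j$ in this basis depend only on $\lambda_j^2$.}

\emph{Step 5: comparison with the Clifford torus.}
The map $\phi$ is itself a full flat parallel surface of complex type. So Steps 1--4 apply to it at the point $0$, with $k=1$. Denote the resulting data by $E^0$, $F^0$, $\lambda_0^2$, where we choose $E^0$ to be a multiple of $d\phi(\partial/\partial z)$. For $|u|=1$, the pair $(uE^0,u^2F^0)$ is another admissible choice. It multiplies $Q$ by $u^3$, and so replaces $\lambda_0^2$ by $u^6\lambda_0^2$.

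Choose $u_j$ with $u_j^6\lambda_0^2=\lambda_j^2$. These numbers have modulus one and distinct sixth powers. By Step~4, the real linear map with
\[
E^j\mapsto u_jE^0,\qquad F^j\mapsto u_j^2F^0
\]
is a homothety $P_j\to T_{\phi(0)}\CP^2$ which preserves the curvature tensor. By (S1) it identifies $N_j$ with a rescaled $\CP^2$. Under these identifications,
\begin{equation}\label{eq:jetflat}
E=(u_jE^0)_j,\qquad h(E,E)=F=(u_j^2F^0)_j,\qquad h(E,\bar E)=0 .
\end{equation}
By~\eqref{eq:jetClifford}, this is the 2-jet of $\Phi_u$. Hence $f$ is a Clifford plane. If $k=1$, then $V=\frakp$.

\paragraph{Fullness of the Clifford planes.}
Let $\Phi_u$ be any Clifford plane, and define $E,F\in V_\C$ by~\eqref{eq:jetflat}. On the $j$-th factor, $(R_{E,F})^2$ is the scalar $9u_j^6\lambda_0^2$. These scalars are distinct, so the projections onto the factors are polynomials in $R_{E,F}$. They therefore preserve every curvature invariant subspace $\bar V\supset V$. Since $V$ projects onto the tangent space of each factor, $\bar V=\frakp$. This completes the proof of Theorem~\ref{th:surfaces}. \qed

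\end{document}
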